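# Planar graphs on few lines, and many vertices on one line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex planar graph has a crossing-free straight-line drawing whose vertices lie on fewer than $\sqrt{24n}$ lines. One set of lines serves all $n$-vertex planar graphs. This answers questions of Felsner and of Chaplick et al. We also prove that every planar graph has a drawing with $\Omega(n^{0.8})$ collinear vertices, improving the bound $\Omega(\sqrt n)$. The optimal exponent for this second problem is exactly the shortness exponent of 3-connected cubic planar graphs. As a consequence, planar graphs can be untangled with $\Omega(n^{0.4})$ vertices fixed, improving $\Omega(n^{1/4})$.

## 1. Introduction

A *drawing* is a crossing-free straight-line drawing. For a planar graph $G$ on $n$ vertices, let $\pi(G)$ be the least number of lines that cover the vertices of some drawing. Let $\bar v(G)$ be the largest number of collinear vertices in a drawing.

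The *circumference* $\operatorname{circ}(J)$ of a graph $J$ is the length of its longest cycle. The *shortness exponent* of 3-connected cubic planar graphs, which are the duals of triangulations, is
$$\sigma=\liminf_{|J|\to\infty}\frac{\log \operatorname{circ}(J)}{\log |J|}.$$
Liu, Yu and Zhang [16] proved $\sigma\ge0.8$. Grünbaum and Walther [15] proved $\sigma\le\log_{23}22<0.986$.

### Previous results

**Few lines.** Chaplick et al. [5] asked whether $\pi(G)=o(n)$ for all planar graphs. Felsner [12] proved $\pi(G)\le\sqrt{2n}$ for 4-connected triangulations and asked whether $O(\sqrt n)$ holds for all planar graphs. To my knowledge, no sublinear general bound was known. In particular, Gordon's recent universal point sets of size $n^{1+o(1)}$ [14] bound the number of points, not the number of lines. The best lower bound was Eppstein's $\Omega(n^{1/3})$ [10].

**One line.** Bose et al. [3] proved $\bar v(G)=\Omega(\sqrt n)$, which has remained the best general bound; see the survey [9]. Dujmović and Morin [8] proved $\Omega(n^{0.8}/\Delta^4)$ for maximum degree $\Delta$ and raised the problem of removing the dependence on $\Delta$. Ravsky and Verbitsky [17] showed that $\bar v(G)=O(\operatorname{circ}(G^*))$ for a triangulation $G$ with dual $G^*$.

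### New results

**Theorem 1.** For every $n\ge4$ there is a set of fewer than $\sqrt{24n}$ lines, each through one of three fixed points, such that every $n$-vertex planar graph has a drawing with all its vertices on these lines.

**Theorem 2.** Every $n$-vertex planar graph satisfies $\bar v(G)=\Omega(n^{\sigma})$, and hence $\bar v(G)=\Omega(n^{0.8})$.

By the bound of Ravsky and Verbitsky, the exponent $\sigma$ is best possible.

Every collinear set is *free*: it can be drawn on any point set of the same size [7]. A free set of size $k$ allows any straight-line representation with crossings to be untangled while $\sqrt k$ vertices stay fixed [9, Lemma 1]. Theorem 2 therefore gives the following.

**Corollary.** Every straight-line representation of an $n$-vertex planar graph can be made crossing-free while keeping $\Omega(n^{0.4})$ vertices fixed.

The previous lower bound was $\Omega(n^{1/4})$ [3]. The best upper bound is $O(n^{0.4948})$ [4].

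Finally, we show that $1/3$ is not the true exponent for $\pi$.

**Theorem 3.** For every $s\in(\sigma,1)$ there are arbitrarily large planar graphs with $\pi(G)=\Omega(n^{1/(1+2s)})$. In particular, $\pi(G)\ge n^{0.336}$ occurs for infinitely many $n$.

The three proofs are independent of each other.

## 2. Proof of Theorem 1

We work in logarithmic coordinates, where the faces of a triangulation become tiles of a hexagon. We show that the tiles can be given equal mass under any positive density. Concentrating the density on about $2n$ lattice points gives a degenerate lattice placement. We then remove the degeneracies by sliding vertices along lattice lines.

Several ideas have precedents. Exponential coordinates appear in [1, 2]. The tilings are closely related to the contact representations of [13]. Using a concentrated density to reach prescribed points is Felsner's idea, from his work on rectangular floorplans [11].

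### 2.1 Schnyder woods

By adding edges, assume that $G$ is a plane triangulation, with outer vertices $r_1,r_2,r_3$ in counterclockwise order. Let $F$ be its set of inner faces, and put $m=|F|=2n-5$. Throughout this section, $\{i,j,k\}=\{1,2,3\}$.

We use the following standard facts, due to Schnyder [18]. The corners of each $f\in F$ can be labelled $f_1,f_2,f_3$ counterclockwise, and the inner edges can be partitioned into three trees, so that:

- **(S1)** The tree $T_i$ is rooted at $r_i$ and spans $r_i$ and the inner vertices. Every corner at $r_i$ has label $i$. We write $u^i$ for the parent in $T_i$ of an inner vertex $u$.
- **(S2)** If the side $f_if_j$ of $f$ is an inner edge, then $f_i=(f_j)^i$ or $f_j=(f_i)^j$.
- **(S3)** For an inner vertex $u$, the faces with $f_k=u$ form a sequence $uw_0w_1,\dots,uw_{\ell-1}w_\ell$, called the *$k$-fan* of $u$. Here $w_0=u^j$, $w_\ell=u^i$, and $w_1,\dots,w_{\ell-1}$ are the children of $u$ in $T_k$. In the face $uw_{s-1}w_s$, the vertex $w_{s-1}$ has label $j$ and $w_s$ has label $i$.
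- **(S4)** There are vectors $b(v)\in\mathbb R^3$ with $b(r_i)=e_i$, such that $b_i(u^i)>b_i(u)$ and $b_j(u^i)<b_j(u)$ for every inner $u$ and all $i\ne j$. These are the normalized face counts of Schnyder's regions.

By (S2) and (S4),
$$b_i(f_i)>b_i(f_j)\qquad(f\in F,\ i\neq j).\tag{1}$$

### 2.2 Placements

Let $\mathbb T$ be the plane $\mathbb R^3/\mathbb R(1,1,1)$. On $\mathbb T$ define the functions and open convex cones
$$d_{ij}(p)=p_i-p_j,\qquad C_i=\{p: d_{ij}(p)>0,\ d_{ik}(p)>0\}.$$
A *lattice point* is a point at which all $d_{ij}$ are integers. Put
$$K=\left\lceil\sqrt{2n/3}-\tfrac12\right\rceil,\qquad H=\{p: |d_{ij}(p)|<K\text{ for all }i\ne j\}.$$
The closed hexagon $\overline H$ contains $M=3K^2+3K+1$ lattice points. Our choice of $K$ gives
$$M>2n>m,\qquad 6K-3<\sqrt{24n}.$$

A *placement* is a map $a:V(G)\to\mathbb T$ with $a(r_i)=Ke_i$. Placements form an affine space of dimension $2(n-3)=m-1$. We abbreviate $d_{ij}(a(v))$ to $d_{ij}(v)$. A placement is *strict* if
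$$d_{ij}(f_j)<d_{ij}(f_i)\qquad(f\in F,\ i\ne j).\tag{2}$$

Applying (2) to the two faces at the edge $uu^i$, and using (S3), gives
$$a(u^i)-a(u)\in C_i.\tag{3}$$
Summing along $T_i$ gives $Ke_i-a(u)\in C_i$ for each $i$. Thus a strict placement puts every inner vertex in $H$.

For $q>1$, map $\mathbb T$ to the plane $X_1+X_2+X_3=1$ by
$$E_q(p)=\frac{(q^{p_1},q^{p_2},q^{p_3})}{q^{p_1}+q^{p_2}+q^{p_3}}.$$

**Lemma 1.** If $a$ is strict, then $E_q\circ a$ is a drawing of $G$ for all sufficiently large $q$.

*Proof.* Choose representatives of the points $a(v)$ in $\mathbb R^3$. The orientation of the image of $f$ is the sign of $\det\big(q^{a_j(f_i)}\big)_{i,j}$. The negative terms of this determinant come from the three transpositions. The exponent of the diagonal term exceeds that of the transposition $(ij)$ by $d_{ij}(f_i)-d_{ij}(f_j)>0$. So the determinant is positive for large $q$. The same holds for $r_1r_2r_3$.

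Extend the vertex map linearly over the inner faces. All triangles have the same orientation, so the resulting map is open on the interior of the triangulated disc. Moreover, the number of preimages of a generic point equals the winding number of the outer triangle about it, which is at most one. Hence the map is injective. ∎

### 2.3 Tiles

The *tile* of $f\in F$ is the open convex polygon
$$
\begin{aligned}
H_f(a)&=\{p: a(f_i)-p\in C_i\text{ for }i=1,2,3\}\\
&=\{p: d_{ij}(f_j)<d_{ij}(p)<d_{ij}(f_i)\text{ for all }i\ne j\}.
\end{aligned}
$$
Let $D_f(a)$ be defined by the corresponding weak inequalities. If $H_f(a)$ is nonempty, then $D_f(a)$ is its closure.

Let $\Omega$ be the set of placements in which every tile is nonempty. It is open and convex, being a projection of a set defined by strict linear inequalities. Its members are strict, so $\Omega$ is bounded and their tiles lie in $H$. It is also nonempty: for $a=Kb$, inequality (1) shows that $H_f(a)$ contains $K(b_1(f_1),b_2(f_2),b_3(f_3))$.

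**Lemma 2.** Let $a\in\Omega$. The tiles are pairwise disjoint and cover $H$ up to a null set. For every inner vertex $u$, the point $a(u)$ is a corner of a tile.

*Proof.* Let $p\in H$ lie on none of the lines $d_{ij}=d_{ij}(v)$. Give each vertex $v$ the unique colour $i$ for which $a(v)-p\in C_i$. Then $r_i$ has colour $i$.

Suppose a face $f$ receives all three colours, with $f_i$ coloured $\tau(i)$. Then $\tau$ is the unique permutation maximizing $\sum_i a_{\tau(i)}(f_i)$. The same observation, applied to a point of the nonempty tile $H_f(a)$, shows that this maximizer is the identity.

So the three-coloured inner faces are exactly those with $p\in H_f(a)$, and they all show the colours $1,2,3$ counterclockwise. By the oriented Sperner lemma, counterclockwise three-coloured inner faces outnumber clockwise ones by exactly one. Thus $p$ lies in exactly one tile. Since tiles are open, the first assertion follows.

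By (3), $d_{ij}(u^j)<d_{ij}(u)<d_{ij}(u^i)$. Hence some face $f$ in the $k$-fan of $u$ satisfies $d_{ij}(f_j)\le d_{ij}(u)\le d_{ij}(f_i)$. Since $u=f_k$, the point $a(u)$ also satisfies the other four inequalities defining $D_f(a)$, and two nonparallel ones hold with equality. So $a(u)$ is a corner of this tile. ∎

**Lemma 3.** Let $\mu$ be a probability measure on $\overline H$ with positive continuous density. There is $a\in\Omega$ with $\mu(H_f(a))=1/m$ for every $f\in F$.

*Proof.* Define $\Phi_\mu(a)=(\mu(H_f(a)))_{f\in F}$. By Lemma 2, this is a continuous map from $\overline\Omega$ to the simplex of probability vectors on $F$. Both sets have dimension $m-1$, and $\Omega$ maps into the interior of the simplex.

First consider the normalized area measure $\lambda$. The map $\Phi_\lambda$ is $C^1$ on $\Omega$. Indeed, inclusion–exclusion over the three slabs defining a tile writes its area as a signed sum of areas of triangles. Each of these areas is a constant times $\max(0,L(a))^2$, with $L$ affine.

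*Claim: the derivative of $\Phi_\lambda$ is nonsingular at every $a\in\Omega$.*

Let $z$ be in its kernel, scaled so that $a_t=a+tz\in\Omega$ for $0\le t\le1$. The inequalities defining a tile are jointly linear in $a$ and $p$. So, for $s,t,t'\in[0,1]$,
$$H_f(a_{(1-s)t+st'})\supseteq(1-s)H_f(a_t)+sH_f(a_{t'}).\tag{4}$$
By the Brunn–Minkowski inequality, $\sqrt{\lambda(H_f(a_t))}$ is concave in $t$. Its derivative at $0$ vanishes, so no tile ever exceeds its initial area. The areas sum to $1$, so every area is constant.

By the equality case of Brunn–Minkowski, $H_f(a_1)=H_f(a)+\nu_f$ for some vector $\nu_f$. Then (4) and equality of areas give $H_f(a_t)=H_f(a)+t\nu_f$. For a Euclidean norm on $\mathbb T$, Lemma 2 yields
$$\int_H|p|^2\,d\lambda=\sum_f\int_{H_f(a)}|p+t\nu_f|^2\,d\lambda\qquad(0\le t\le1).$$
The coefficient of $t^2$ on the right is $\sum_f\lambda(H_f(a))|\nu_f|^2$, and it must vanish. So no tile moves. Each $a_t(u)$ with $u$ inner is a corner of a tile, so it stays in a finite set. Hence $z=0$, proving the claim.

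Since $\Omega$ is connected, the Jacobian of $\Phi_\lambda$ has constant sign. At each point of $\partial\Omega$ some tile is empty, so the corresponding coordinate of both $\Phi_\lambda$ and $\Phi_\mu$ is zero. Thus the linear homotopy from $\Phi_\lambda$ to $\Phi_\mu$ maps $\partial\Omega$ into the boundary of the simplex.

The two maps therefore have the same Brouwer degree, which is constant over the interior of the simplex. Computing it at a point of $\Phi_\lambda(\Omega)$ shows that it is nonzero. So $\Phi_\mu(\Omega)$ contains every interior point of the simplex. ∎

### 2.4 A lattice placement

**Lemma 4.** There is a placement $a$ on lattice points such that every $D_f(a)$ contains at least two points.

*Proof.* Take measures $\mu_s$ as in Lemma 3 that converge weakly to the uniform distribution on the $M$ lattice points of $\overline H$. Let $a_s$ be the corresponding placements. Passing to a subsequence, assume $a_s\to a^*$.

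A lattice point outside $D_f(a^*)$ has a neighbourhood that misses $H_f(a_s)$ for all large $s$. If $D_f(a^*)$ contained at most one lattice point, we would get
$$1/m=\lim_s\mu_s(H_f(a_s))\le1/M,$$
which is false. So we can choose two lattice points $p_f,p'_f\in D_f(a^*)$ for each $f$.

The conditions $p_f,p'_f\in D_f(a)$ are inequalities of the form $a_i(v)\ge a_j(v)+c$ with $c\in\mathbb Z$. They hold for $a^*$. They still hold after we choose a representative of each inner point $a^*(v)$ and round its three coordinates down. ∎

### 2.5 Breaking ties

**Lemma 5.** There is a strict placement in which, at every vertex, some $d_{ij}$ is an integer.

*Proof.* Take $a$ from Lemma 4. It satisfies the weak form of (2). In particular, $d_{ij}$ is nondecreasing along the path $w_0,\dots,w_\ell$ of any $k$-fan.

Call an equality $d_{ij}(f_j)=d_{ij}(f_i)$ a *$k$-tie involving $f_i$ and $f_j$*. Call an inner vertex $u$ *$i$-short* if $a(u^i)-a(u)\notin C_i$. There are no ties on outer edges, so (S2) gives:

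**(a)** *In a $k$-tie, either $f_j$ is $i$-short and $f_i=(f_j)^i$, or $f_i$ is $j$-short and $f_j=(f_i)^j$.*

The two points in each $D_f$ give a second fact.

**(b)** *A vertex involved in an $i$-tie is not $i$-short.*

To prove (b), let $u=f_k$ be an inner vertex with $d_{jk}(f_j)=d_{jk}(u)$. Choose $p\in D_f(a)$ different from $a(u)$. Then $d_{jk}(p)=d_{jk}(u)$ and $d_{ik}(p)\ge d_{ik}(u)$. The latter inequality is strict because $p\ne a(u)$. Hence $d_{ij}(p)>d_{ij}(u)$.

Let $g$ be the last face of the $k$-fan of $u$, so that $g_i=u^i$. There is $p'\in D_g(a)$ with $d_{ij}(p')\ge d_{ij}(p)$. If $g=f$, take $p'=p$. Otherwise any point of $D_g(a)$ works, because
$$d_{ij}(p)\le d_{ij}(f_i)\le d_{ij}(g_j)\le d_{ij}(p').$$
Thus $d_{ij}(p')>d_{ij}(u)$. Also $d_{jk}(p')\ge d_{jk}(u)$, since $g_k=u$. These two inequalities give $p'-a(u)\in C_i$. Adding $a(u^i)-p'\in\overline{C_i}$ gives $a(u^i)-a(u)\in C_i$, proving (b).

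Call a vertex *flexible* if it is short for at least two indices, and *rigid* otherwise. By (b), all ties involving a given flexible vertex have the same index. Let $h_i$ denote depth in $T_i$. For rigid $u$ define
$$y(u)=\begin{cases}-h_i(u)e_i&\text{if $u$ is $i$-short},\\0&\text{if $u$ is not short for any index.}\end{cases}$$
In particular, $y$ vanishes on the outer vertices.

For each $k$, fix an order $i,j$ of the other two indices. Let $\Gamma_k$ be the digraph with an arc $f_j\to f_i$ for each $k$-tie. It is acyclic by (1). By (a), each arc is of one of two kinds:

- *ascending*: $w\to w^i$, where $w$ is $i$-short;
- *descending*: $w^j\to w$, where $w$ is $j$-short.

**(c)** *If $\Gamma_k$ has a directed path from a rigid vertex $u$ to a different rigid vertex $v$, then $d_{ij}(y(u))<d_{ij}(y(v))$.*

Suppose the path has a descending arc followed by an ascending arc, $w^j\to w\to w^i$. Then $d_{ij}(w^j)=d_{ij}(w^i)$, so $d_{ij}$ is constant along the path $w_0,\dots,w_\ell$ of the $k$-fan of $w$. That path therefore lies in $\Gamma_k$, and we reroute along it. This replaces $w$ by its children in $T_k$, so it decreases the sum of the sizes of the $T_k$-subtrees rooted on the path.

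Repeating this step, we reach a path of ascending arcs followed by descending arcs. If both kinds occur, then
$$d_{ij}(y(u))=-h_i(u)<0<h_j(v)=d_{ij}(y(v)).$$
If all arcs ascend, then $v$ is a proper ancestor of $u$ in $T_i$, and
$$d_{ij}(y(u))=-h_i(u)<-h_i(v)\le d_{ij}(y(v)).$$
The case in which all arcs descend is symmetric. This proves (c).

A strictly increasing real function on a subset of a finite poset extends, one element at a time, to the whole poset. So (c) gives a function $\theta_k$ on $V(G)$ that increases strictly along the arcs of $\Gamma_k$ and equals $d_{ij}\circ y$ on rigid vertices.

For a flexible vertex $u$ involved in $k$-ties, put $y(u)=\theta_k(u)e_i$, so that $d_{ij}(y(u))=\theta_k(u)$. This is unambiguous, since $k$ is unique. Put $y=0$ on any remaining vertices.

Every tie now satisfies $d_{ij}(y(f_j))<d_{ij}(y(f_i))$. Hence $a+\varepsilon y$ is strict for small $\varepsilon>0$. Each vertex has moved from a lattice point by a multiple of a single $e_i$, and such a move preserves $d_{jk}$. ∎

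**Proof of Theorem 1.** Take the placement of Lemma 5. The inner vertices lie in $H$, and $d_{jk}(r_i)=0$. So every vertex lies on a line $d_{ij}=s$ with $s\in\mathbb Z$ and $|s|\le K-1$. By Lemma 1, for large $q$ we obtain a drawing with all vertices on the lines
$$X_i=q^sX_j\qquad(1\le i<j\le3,\ |s|\le K-1).$$
There are $6K-3<\sqrt{24n}$ such lines, each through one of $e_1,e_2,e_3$. There are finitely many $n$-vertex triangulations, so one value of $q$ works for all of them. ∎

## 3. Proof of Theorem 2

In this section triangulations are simple, lie on the sphere, and have at least four vertices.

A *split* is a red–blue vertex colouring in which both colour classes are nonempty and connected. By planar duality, the bichromatic faces of a split form a cycle in the dual, and every dual cycle arises in this way. If the edges have weights, the *weight* of a split is the total weight of its bichromatic edges.

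Dujmović and Morin [8] start with a long dual cycle and modify it. We instead contract the graph before choosing a cycle. The first lemma, a variant of their curve construction, makes this possible.

### 3.1 Minors and marked faces

We use the following theorem of Da Lozzo et al. [6]. Let $S$ be a vertex set of a plane graph. Suppose a Jordan curve contains $S$, meets the interior of some face, and meets each closed edge in at most one point. Then the graph has a drawing in which $S$ is collinear.

**Lemma 6.** If a triangulation $G$ has a $K_{2,t}$ minor, then $\bar v(G)\ge t/5$.

*Proof.* Let $A,B$ be the two branch sets on the side of size two. Take an $A$–$B$ path through each of the other $t$ branch sets. Keep one interior vertex of each path, and absorb the rest of the path into $A$ and $B$. Each kept vertex now has neighbours in both connected sets $A$ and $B$. Let $S$ be an independent set of at least $t/5$ kept vertices.

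The graph $G-S$ is connected. Its faces are the faces of $G$ that avoid $S$, and one face for each $v\in S$, bounded by the neighbours of $v$. Extend $A,B$ to a split of $G-S$. The corresponding dual cycle is a Jordan curve that passes once through the face of every $v\in S$.

Within that face, route the curve through $v$, using only the two triangles of $G$ at its entry and exit edges. The theorem of Da Lozzo et al. now applies. ∎

**Lemma 7.** If $m$ faces of a triangulation $G$ are marked, then some split has at least $m^\sigma$ bichromatic marked faces.

With exponent $0.8$, this follows from [16, Theorem 1.1]. To obtain the exponent $\sigma$, we use the standard substitution construction.

*Proof.* Let $t$ be the maximum number of bichromatic marked faces in a split. Any three vertices of the 3-connected dual lie on a cycle. So we may assume $m\ge4$ and $t\ge3$.

Take a rooted tree in which all leaves have depth $h$ and all other nodes have degree $m$. Put a copy of $G$ at each node. Glue adjacent copies along marked faces, using each marked face at most once. The result is a triangulation $G_h$ with at least $(m-1)^h$ faces.

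Consider a split of $G_h$. The gluing triangles are cliques, so on each copy the colouring is a split or is constant. If a gluing triangle is monochromatic, then the other colour occurs on only one side of it. Hence the nonconstant copies form a subtree whose edges correspond to bichromatic marked faces.

This subtree has maximum degree at most $t$, so it has $O((t-1)^h)$ nodes. Thus $\operatorname{circ}(G_h^*)=O((t-1)^h)$. Letting $h\to\infty$, the definition of $\sigma$ gives $t-1\ge(m-1)^\sigma$. Therefore $t\ge m^\sigma$. ∎

### 3.2 Chains of separating triangles

Call an edge *loose* if it lies in no separating triangle. In a triangulation with at least five vertices, contracting a loose edge and merging parallel edges gives a triangulation.

Cutting a triangulation $G$ along all its separating triangles gives the standard tree of *pieces*. The tree edges correspond to the separating triangles. Each piece is $K_4$, the octahedron, or a 4-connected triangulation with at least ten faces.

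For a piece $Q$, let $\phi(Q)$ be its number of faces and $\delta(Q)$ its degree in the tree. Exactly $\delta(Q)$ of its faces are separating triangles of $G$. The others are faces of $G$, and we call them *true* faces. An edge of $Q$ is loose in $G$ exactly when it lies on none of these $\delta(Q)$ triangles. Consequently:

**(P)** *A piece $Q$ has at most $3\delta(Q)$ non-loose edges, and each lies on at most one true face of $Q$.*

A *link* is a piece that is a $K_4$ and has $\delta=2$. A *chain* is a maximal path of links in the tree. All other pieces are *core* pieces. Put
$$\kappa=\kappa(G)=\sum_{Q\text{ core}}\phi(Q).$$
Suppressing the links gives a tree on the core pieces, with unchanged degrees.

**Lemma 8.** Let $G$ be a triangulation with $N$ vertices. There is a triangulation $G_0$ with nonnegative integer edge weights such that:

1. the total weight is at least $N/3-2\kappa$, and at most $\kappa$ edges have positive weight;
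2. if $G_0$ has a split of weight $t$, then $G$ has a $K_{2,t}$ minor, and $G$ has a split with at least $t$ bichromatic loose edges.

*Proof.* There are fewer than $\kappa$ chains. If $L$ is the number of links, then
$$N=3+L+\sum_{Q\text{ core}}\big(\phi(Q)/2-1\big)\le L+\kappa.$$

A chain of $k$ links has successive separating triangles $\Delta_0,\dots,\Delta_k$. Each $\Delta_s$ arises from $\Delta_{s-1}$ by replacing one vertex with a new one, and the edge joining these two vertices is loose. These $k$ edges form three disjoint paths from $\Delta_0$ to $\Delta_k$, where a path may be a single vertex. Each $\Delta_s$ has one vertex on each path. So every vertex of one path has a neighbour on each of the other two.

Let $P$ be a longest of the three paths, and let $I(P)$ be its set of interior vertices. Then $|I(P)|\ge k/3-1$, and no piece outside the chain meets $I(P)$.

Contract all three paths in every chain. This glues the core pieces directly to one another along faces, in a tree pattern, so the result is a triangulation $G_0$. For each chain, add weight $|I(P)|$ to the edge joining the images of its other two paths. The total weight is at least $L/3-\kappa$, which proves assertion 1.

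Pull a split of $G_0$ of weight $t$ back to a split of $G$. Let $I$ be the union of the sets $I(P)$ over the chains whose other two paths have different colours. Then $|I|=t$. Every vertex of $I$ has neighbours of both colours outside $I$.

Both colour classes stay connected when $I$ is deleted. Indeed, suppose $P$ is red, and let $P'$ be the other red path of its chain. Outside $I(P)$, every red neighbour of $I(P)$ lies on $P'$ or is an end of $P$. The path $P'$ and the two ends of $P$ form a connected red set that avoids $I$. So a red path through $I(P)$ can be rerouted through this set.

This gives the $K_{2,t}$ minor. It also shows that every recolouring of $I$ gives a split. Recolour each $I(P)\subseteq I$ so that the colours alternate along $P$, starting from one end. This makes at least $t$ loose edges bichromatic. ∎

### 3.3 Weighted edges

**Lemma 9.** There is a constant $c>0$ such that every triangulation with nonnegative integer edge weights of total $W$ has a split of weight at least $cW^\sigma$.

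*Proof.* Since $\sigma<1$, we can choose $\eta\in(0,1)$ and then $\gamma\in(0,\eta/36]$ with
$$(1-\sigma)\eta^{\sigma-1}\ge1,\qquad(1-\sigma)\frac{\eta}{18}\gamma^{\sigma-1}\ge1.$$
Put $c=\frac12(\gamma/11)^\sigma$. Take a counterexample $G$ that minimizes first $W$ and then its number $N$ of vertices. Clearly $W\ge1$. Also $N\ge5$, because some vertex of $K_4$ meets at least half of the weight.

Minimality of $W$ has the following consequence.

**(∗)** *Suppose a weighted triangulation has total weight $W'$ and at most $s$ edges of positive weight, where $0<s<W$. Then it has a split of weight at least $c(1-\sigma)W's^{\sigma-1}$.*

To see this, let $w_1\ge w_2\ge\cdots$ be the positive weights, and let $t$ be the maximum weight of a split. Applying the lemma with unit weights on the $j$ heaviest edges, and zero elsewhere, gives $t\ge cj^\sigma w_j$. Hence
$$W'\le\frac tc\sum_{1\le j\le s}j^{-\sigma}\le\frac{t\,s^{1-\sigma}}{c(1-\sigma)},$$
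which proves (∗).

By (∗) with $s=\eta W$, the counterexample has more than $\eta W$ edges. So $N>\eta W/3$.

Every loose edge has positive weight. Otherwise we could contract a loose edge of weight zero, adding the weights of merged edges. Splits pull back with the same weight, so this would give a smaller counterexample.

*Case 1: $\kappa\le\gamma W$.* The triangulation $G_0$ of Lemma 8 has total weight at least $\eta W/18$, carried by at most $\gamma W$ edges. By (∗), it has a split of weight at least $cW^\sigma$. So $G$ has a split with at least that many bichromatic loose edges, a contradiction.

*Case 2: $\kappa>\gamma W$.* Call a face of $G$ *rich* if at least two of its edges are loose. Let $\rho$ be the number of rich faces and $h$ the number of core pieces.

By (P), a piece has at most $3\delta/2$ true faces that are not rich. So it has at least $\phi-5\delta/2$ rich faces. The degrees of the core pieces sum to less than $2h$, and therefore $\rho\ge\kappa-5h$.

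A core piece with $\delta\le2$ has a rich face, since either $\delta\le1$ and $\phi\ge4$, or $\delta=2$ and $\phi\ge8$. At least half of the nodes of a tree have degree at most two. Thus $h\le2\rho$, and so $\rho\ge\kappa/11$.

By Lemma 7, some split has at least $\rho^\sigma$ bichromatic rich faces. Each of these faces has two bichromatic edges, of which at least one is loose. An edge lies on two faces, so the split has weight at least $\rho^\sigma/2\ge cW^\sigma$. This is again a contradiction. ∎

### 3.4 Completing the proof

By adding edges, assume that $G$ is a triangulation. We may also assume $n\ge25$. Take an independent set $S$ of size at least $n/5$.

Repeatedly contract loose edges with no end in $S$, until none remains. The set $S$ survives and stays independent. We obtain a triangulation $G'$ with $N\ge n/5\ge5$ vertices, in which every edge avoiding $S$ is non-loose. By Lemma 6, it suffices to find a $K_{2,t}$ minor in $G'$ with $t=\Omega(N^\sigma)$.

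Every face of $G'$ has an edge avoiding $S$. By (P), every piece therefore satisfies $\phi-\delta\le3\delta$, that is,
$$\phi\le4\delta.$$
So no piece has degree zero, every leaf is a $K_4$, and a piece of degree two is a $K_4$ or an octahedron.

An octahedron cannot have degree two. The independent set $S$ misses one of its equatorial 4-cycles. The four edges of that cycle are non-loose and no two share a face, which forces $\delta\ge4$.

Thus no core piece has degree two. If the tree has $\ell\ge2$ leaves, there are fewer than $2\ell$ core pieces, and their degrees sum to less than $4\ell$. Hence $\kappa=\kappa(G')<16\ell$.

If $\kappa\le N/12$, then Lemmas 8 and 9 give a $K_{2,t}$ minor with $t\ge c(N/6)^\sigma$.

Otherwise $\ell>N/192$. Each leaf contains a vertex of degree three in $G'$. These $\ell$ vertices are pairwise nonadjacent, since $N\ge5$. Mark one face at each of them. By Lemma 7, some split makes $t\ge\ell^\sigma>1$ marked faces bichromatic.

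None of the $t$ corresponding vertices is a colour class by itself, since then only one marked face would be bichromatic. So each has neighbours of both colours. Their neighbourhoods are cliques, so deleting them leaves both colour classes connected. This gives a $K_{2,t}$ minor with $t\ge(N/192)^\sigma$, and proves Theorem 2. ∎

## 4. Proof of Theorem 3

We combine Eppstein's nested-cycle argument [10] with short dual cycles.

Since $s>\sigma$, there are triangulations $B$ with arbitrarily many faces, say $m$, and with $\operatorname{circ}(B^*)\le m^s$. Put $d=\lceil m^{s-1/2}\rceil$. Insert $d$ vertex-disjoint nested triangles into each face of $B$, and add edges to obtain a triangulation $G$. It has $n=\Theta(m^{s+1/2})$ vertices.

Consider a drawing of $G$ with its vertices on $\ell$ lines. The embedding of $G$ on the sphere is unique. So $m-1$ faces of $B$ are drawn as bounded triangles, each containing its $d$ nested triangles. At most $\binom\ell2$ of these faces contain a crossing of two of the lines in their interior.

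Let $R$ be one of the other bounded faces. Each nested triangle in $R$ has a corner whose covering line misses the interior of that triangle. Otherwise the lines through two of its corners would cross inside it. Such a line misses all the triangles nested further inside. Hence at least $d$ distinct lines meet the interior of $R$.

On the other hand, a line meets the interiors of at most $m^s$ faces of $B$. Indeed, after a slight translation it still meets those faces and avoids all vertices. The faces it then meets, including the outer face, form a dual cycle. Therefore
$$m-1\le\binom\ell2+\frac{\ell m^s}{d}\le\frac{\ell^2}{2}+\ell\sqrt m.$$
It follows that $\ell=\Omega(\sqrt m)=\Omega(n^{1/(1+2s)})$. Taking $s=0.986$ gives an exponent greater than $0.336$. ∎

## 5. Open problems

The worst-case exponent of $\pi$ now lies between $1/(1+2\sigma)>0.336$ and $1/2$, and its value is open. The proof of Theorem 1 uses a degree argument, and we do not give a polynomial-time algorithm. For collinear and free sets, determining the exponent is now the same problem as determining $\sigma$.
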